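\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbf E}
\newcommand{\Prob}{\mathbf P}
\newcommand{\Fl}{\mathcal F}
\newcommand{\B}{\mathcal B}
\newcommand{\Ga}{\mathcal G}
\newcommand{\quot}{\mathcal C}
\newcommand{\cw}{P^\vee}
\newcommand{\tmu}{\widetilde\mu}
\newcommand{\liou}{\mathfrak m}
\newcommand{\bd}{\partial_\infty}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Measure rigidity on buildings]{Measure rigidity for Weyl chamber flows on quotients of Euclidean buildings}
\author{Claude}
\date{Autonomous unpublished manuscript}

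\begin{abstract}
We study the invariant measures of the multiparameter shift on the sectors of a compact quotient of an irreducible Euclidean building of dimension at least two. The building may be exotic. We show that an ergodic measure is a component of the uniform measure on a closed subbuilding, unless every root that carries entropy is parallel or orthogonal to one fixed root. In type $\widetilde A_n$ we treat all ergodic measures of positive entropy: such a measure is uniform on a closed subbuilding or is carried by the parallel set of a singular closed geodesic.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

The leading resonance of a hyperbolic dynamical system singles out an invariant measure, and weighted transfer operators produce an infinite dimensional family of further ones, the Gibbs measures. The first half of this picture persists in higher rank. Resonances of Anosov actions were constructed in \cite{BGHW}, and the leading one yields the SRB measures \cite{BGW24}. Hilgert, Kahl and Weich \cite{HKW26} recently defined resonances for the Weyl chamber flow on compact quotients of Euclidean buildings, a multidimensional subshift that goes back to Mozes \cite{Moz95}. This article concerns the second half of the picture for that system: which other invariant measures does it have?

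On homogeneous spaces this is the measure rigidity problem, which originates in the work of Furstenberg \cite{Fur67}, Rudolph \cite{Rud90} and Katok and Spatzier \cite{KS96}. The high entropy method of Einsiedler and Katok \cite{EK03,EK05} and the low entropy method of Lindenstrauss \cite{Lin06} led to a classification of the measures of positive entropy on $\mathrm{SL}_d(\Z)\backslash\mathrm{SL}_d(\R)$ \cite{EKL06}, and then for maximal split tori on arithmetic quotients in characteristic zero \cite{EL15}. Both methods produce invariance under unipotent elements, after which Ratner's theorem applies. Positive characteristic is harder, and there the analogue of Rudolph's theorem is false \cite{Ein04}. The closest result to ours is due to Einsiedler, Lindenstrauss and Mohammadi \cite{ELM20}, who use \cite{MS18} to classify the measures of positive entropy for lattices of inner type in $\mathrm{SL}_d$ over a local function field. For other groups they treat joinings and leave the general problem open.

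In dimension two there are also many exotic buildings with compact quotients. They do not come from algebraic groups, so the unipotent subgroups on which the above arguments rest are not available. For these buildings the natural invariant measure was constructed and shown to be ergodic in \cite{BCL19,BFL23,LW26}, as a main step towards non-linearity and the normal subgroup theorem. We know of no earlier classification of invariant measures in this setting. The argument given here uses only the building axioms, so it covers exotic buildings and Bruhat--Tits buildings of every type and characteristic at once.

We now describe the setting. Let $\Delta$ be a locally finite Euclidean building whose root system is irreducible of rank $n\geq2$, and let $\quot=\Gamma\backslash\Delta$ be a compact local building as in \cite{HKW26}. The dominant coweights $\lambda$ act on the space $\mathcal S(\quot)$ of sectors by shifts $\sigma_\lambda$. The natural extension of this action is an action of the whole coweight lattice $\cw$, and the two actions have the same invariant probability measures. Let $\Phi$ be the set of roots $\alpha$ such that $2\alpha$ is not a root. We will see that the entropy of an ergodic measure $\mu$ has the form
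\begin{equation}\label{eq:entropy}
h_\mu(\sigma_\lambda)=\sum_{\alpha\in\Phi^+}h_\alpha\,|\alpha(\lambda)|\qquad(\lambda\in\cw)
\end{equation}
with unique coefficients $h_\alpha=h_{-\alpha}\geq0$. The roots that carry entropy form the set
\[
\Phi_\mu:=\{\alpha\in\Phi\mid h_\alpha>0\}.
\]
Two roots, or two walls, are \emph{oblique} if they are neither parallel nor orthogonal.

The basic examples of invariant measures come from subbuildings $Y\subset\Delta$ of full dimension, not necessarily thick. Call $Y$ \emph{closed} if its stabilizer in $\Gamma$ acts cocompactly on it. A uniformly chosen sector of a closed subbuilding defines an invariant probability measure $\mu_Y$, the \emph{Liouville measure} of $Y$. An ergodic measure is \emph{homogeneous} if it is the normalized restriction of some $\mu_Y$ to an invariant set of positive measure. Our main result is the following.

\begin{thm}\label{thm:A}
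Let $\mu$ be an ergodic invariant probability measure on $\mathcal S(\quot)$. If every root is oblique to some root in $\Phi_\mu$, then $\mu$ is homogeneous. If $\Phi_\mu=\Phi$, then $\mu=\mu_Y$ for a closed subbuilding $Y$.
\end{thm}

The hypothesis fails exactly when $\Phi_\mu\subset\{\pm\beta\}\cup\beta^\perp$ for some root $\beta$, which is the root configuration of a product with a tree factor. Some exception of this kind is necessary. If a subbuilding $\R\times T$ with a branching tree $T$ is closed, then all Gibbs measures of the geodesic flow on the quotient of $T$ give invariant measures. This is the analogue of an example of Rees, see \cite{EK03}. In type $\widetilde A_n$ we can also locate the exceptional measures.

\begin{thm}\label{thm:B}
Let $\quot$ be of type $\widetilde A_n$, $n\geq2$, and let $\mu$ be an ergodic invariant probability measure with $h_\mu(\sigma_\lambda)>0$ for some $\lambda$. Then one of the following holds.
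\begin{enumerate}[(i)]
\item $\Phi_\mu=\Phi$, and $\mu$ is the Liouville measure of a closed subbuilding.
\item Some element of $\Gamma$ has a singular axis $\ell$ such that almost every sector has a lift in the parallel set of $\ell$.
\end{enumerate}
If $n=2$ and (ii) is the only alternative that holds, then $\Gamma$ contains $F_2\times\Z$, where $F_2$ is free of rank two.
\end{thm}

For $n=2$ the parallel set is the product of a line and a tree, so the exceptions are of rank one. Theorem \ref{thm:B} thus extends the theorem of Einsiedler, Katok and Lindenstrauss to all buildings of type $\widetilde A_2$. Two cases are not treated here: measures of zero entropy and, outside type $\widetilde A_n$, the general measure with $\Phi_\mu\subset\{\pm\beta\}\cup\beta^\perp$.

As an application we obtain an entropy gap. Let $M_\lambda$ be the degree of $\sigma_\lambda$, so that $\log M_\lambda$ is its topological entropy.

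\begin{cor}\label{cor:C}
Let $\Delta$ be thick and strongly regular with largest parameter $q$, and let $\lambda$ be strongly dominant. Every ergodic invariant probability measure $\mu\neq\mu_\Delta$ satisfies
\[
h_\mu(\sigma_\lambda)\leq\log M_\lambda-\frac1{2q},\qquad\text{and in type $\widetilde A_2$}\qquad h_\mu(\sigma_\lambda)\leq\frac12\log M_\lambda .
\]
The same bounds hold for the topological entropy of $\sigma_\lambda$ on every proper closed subset of $\mathcal S(\quot)$ that is invariant under all shifts.
\end{cor}

In type $\widetilde A_2$, forbidding a single finite pattern therefore costs at least half of the entropy, however large the pattern is. On a regular graph the cost of forbidding a path tends to zero with its length.

The proofs study the information needed to continue a piece of an apartment across one wall. For half-apartments this is a version of the half-space entropy of Kitchens and Schmidt \cite{KiS00}, see also \cite{EW05}. Corollary \ref{cor:product} and Proposition \ref{prop:sym} are our counterparts of the product structure of \cite{EK03,Lin06} and of the symmetry of entropy in \cite{EKL06}, and the idea of removing extremal roots one at a time comes from the former. The new ingredient is a summability estimate for long finite tubes. Together with the geometry of rank two residues it shows that conditional probabilities along a growing tube converge almost surely to reciprocals of integers. This replaces both the low entropy method and Ratner's theorem.

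The article is organized as follows. Section \ref{sec:setting} fixes the notation, and Section \ref{sec:entropy} contains the summability estimate. In Section \ref{sec:fold} we show that information is invariant under reflections in branching walls. Section \ref{sec:quant} deduces the convergence just mentioned and constructs closed geodesics. Section \ref{sec:sub} constructs the subbuilding and proves that it has finite volume. These sections apply to every discrete group $\Gamma$, including non-uniform lattices and groups with torsion. The results above are deduced in Section \ref{sec:appl}.

\section{General Setting}\label{sec:setting}

\subsection{Regions and Flats}

Our reference for buildings is \cite{AB08}. Let $R$ be an irreducible root system of rank $n\geq2$ with Coxeter complex $\Sigma$ and extended affine Weyl group $W_{\rm ext}$. The system $\Phi=\{\alpha\in R\mid2\alpha\notin R\}$ is reduced. The half-apartments of $\Sigma$ are the sets
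\[
a_{\alpha,k}=\{x\mid\alpha(x)\leq k\},\qquad\alpha\in\Phi,\ k\in\Z .
\]
We call $\alpha$ the \emph{direction} of $a=a_{\alpha,k}$. We write $\partial a$ for its wall, $\bar a$ for the opposite half-apartment, and $s_H$ for the reflection in a wall $H$.

Let $\Delta$ be a Euclidean building of type $R$, with its maximal system of apartments, in which each panel lies in at most $q+1$ chambers. A \emph{flat} is a type-rotating isomorphism $f$ from $\Sigma$ onto an apartment. The flats form a locally compact space $\Fl$, on which $\cw$ acts by $\sigma_\lambda f=f(\cdot+\lambda)$.

\begin{defi}[Regions and Sides]
A \emph{region} is an intersection of half-apartments that contains a chamber. We write $[S]$ for the intersection of all half-apartments containing $S$. A region $\Omega$ is determined by its \emph{support numbers}
\[
k_\alpha(\Omega)=\inf\{k\in\Z\mid\Omega\subset a_{\alpha,k}\}.
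\]
A half-apartment $a\supset\Omega$ is a \emph{side} of $\Omega$ if some chamber $c\subset\Omega$ has a panel in $\partial a$. In this case we put $\Omega^a=[\Omega\cup c']$, where $c'=s_{\partial a}c$. The \emph{cylinder} $[f]_\Omega$ is the set of flats that agree with $f$ on $\Omega$.
\end{defi}

\begin{lem}\label{lem:regions}
Let $\Omega,a,c,c'$ be as above.
\begin{enumerate}[(i)]
\item Passing from $\Omega$ to $\Omega^a$ raises the support number in the direction of $a$ by one and changes no other. In particular $\Omega^a$ does not depend on $c$.
\item Two flats that agree on a union $S$ of chambers agree on $[S]$. The extensions of $f|_\Omega$ to $\Omega^a$ correspond bijectively, via the image of $c'$, to the chambers other than $f(c)$ that contain $f(c\cap c')$.
\item Let $\Omega'\supset\Omega$ be a region such that only finitely many half-apartments contain $\Omega$ but not $\Omega'$. Then $\Omega'$ is obtained from $\Omega$ by successive steps $\Omega''\mapsto(\Omega'')^b$, where $b$ runs through these half-apartments.
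\end{enumerate}
\end{lem}

\begin{proof}
The only half-apartment containing $c$ but not $c'$ is $a$, which gives (i). Regions are exactly the combinatorially convex sets of chambers, and a gallery of reduced type is determined by its type and its ends. This gives the uniqueness statements in (ii). Every chamber of $f(\Omega)$ projects to $f(c)$ on the panel $f(c\cap c')$. Hence each choice of the image of $c'$ defines an isometry on $\Omega\cup c'$, and this extends to $\Sigma$ by \cite[Theorem 5.73]{AB08}. For (iii), repeatedly add a chamber of $\Omega'$ adjacent to the current region and use (i).
\end{proof}

\subsection{Invariant Measures and Subbuildings}

Let $\Gamma$ be a group of type-rotating automorphisms of $\Delta$ with finite chamber stabilizers. Throughout, $\mu$ is a $\cw$-invariant and ergodic probability measure on $\Gamma\backslash\Fl$, and $\tmu$ is its lift to a $(\Gamma\times\cw)$-invariant Radon measure on $\Fl$. If $\quot=\Gamma\backslash\Delta$ is a compact local building, restriction to the fundamental sector identifies $\Gamma\backslash\Fl$ with the natural extension of $\mathcal S(\quot)$.

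\begin{defi}[Subbuildings and Liouville Measures]
A \emph{subbuilding} is a non-empty combinatorially convex set $Y$ of chambers such that each panel of $Y$ lies in at least two chambers of $Y$. It is itself a building of type $R$. For a flat $f$ in $Y$ and a wall $K$, let $q^Y_K(f)+1$ be the number of chambers of $Y$ on a panel of $f(K)$. By Lemma \ref{lem:regions}, applied to $Y$, this does not depend on the panel, and the formula
\[
\liou_Y([f]_\Omega)=\prod_{K\cap\operatorname{int}\Omega\neq\emptyset}q^Y_K(f)^{-1}\qquad(\Omega\text{ bounded})
\]
defines a $\cw$-invariant measure on the flats in $Y$. Let $\Gamma_Y$ be the stabilizer of $Y$. We say that $Y$ has \emph{finite volume} if
\[
\sum_{d\in\Gamma_Y\backslash Y}|\operatorname{Stab}_{\Gamma_Y}(d)|^{-1}<\infty .
\]
Then $\sum_{Y'\in\Gamma Y}\liou_{Y'}$ is a multiple of the lift of a probability measure $\mu_Y$, the \emph{Liouville measure} of $Y$. Homogeneous measures are defined as in the introduction.
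\end{defi}

For a compact local building, the subbuildings of finite volume are the closed ones.

\subsection{Conditional Information}

Let $\B_\Omega$ be the $\sigma$-algebra on $\Fl$ generated by $f|_\Omega$. We always condition with respect to $\tmu$. This makes sense because the cylinders over one chamber $c\subset\Omega$ form a countable partition into sets of finite measure. For a $\Gamma$-invariant function $u$ we put
\[
\E u:=\int u\,d\mu=\int w(f(c))\,u(f)\,d\tmu(f),
\]
where $c$ is any chamber of $\Sigma$ and $w\geq0$ satisfies $\sum_{\gamma\in\Gamma}w(\gamma d)=1$ for all chambers $d$. Thus conditioning on $\B_\Omega$ preserves both $\Gamma$-invariance and the mean $\E$, and the usual rules for conditional entropy hold for equivariant random variables.

Suppose that $Z$ has at most $k$ possible values given a $\sigma$-algebra $\Ga$. We write $I(Z\mid\Ga)$ for minus the logarithm of the conditional probability of the value that occurs. It exceeds $t$ with probability at most $ke^{-t}$, so for fixed $k$ these functions are uniformly integrable.

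\begin{lem}\label{lem:ratio}
Let $\Ga_N\subset\Ga_N'$, let $D$ be a $\Gamma$-invariant event lying in all $\Ga_N$, and put $\delta_N=1_D\big(I(Z_N\mid\Ga_N)-I(Z_N\mid\Ga'_N)\big)$. Then $\E\delta_N\geq0$. If $\E\delta_N\to0$, then $\delta_N\to0$ in probability. If $\sum_N\E\delta_N<\infty$, then $\delta_N\to0$ almost surely.
\end{lem}

\begin{proof}
Summing over the values of $Z_N$ gives $\E[e^{-\delta_N}\mid\Ga_N']\leq1$. Hence $\E(e^{-\delta_N}-1+\delta_N)\leq\E\delta_N$. The function $e^{-x}-1+x$ is non-negative, and it is bounded away from zero outside every neighborhood of $0$.
\end{proof}

For sequences of numbers we write $x_N\equiv y_N$ if $\sum_N|x_N-y_N|<\infty$. For sequences of functions we write $x_N\approx y_N$ if $x_N-y_N\to0$ almost surely.

\section{Entropy of Half-Apartments}\label{sec:entropy}

\subsection{Crossing a Wall}

\begin{defi}[Information of a Side]
For a side $a$ of a region $\Omega$ we put
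\[
\iota(a,\Omega)=I(f|_{\Omega^a}\mid\B_\Omega),\qquad h(a,\Omega)=\E\,\iota(a,\Omega)\in[0,\log q].
\]
We abbreviate $\iota(a)=\iota(a,a)$ and $h(a)=h(a,a)$. We say that $a$ \emph{branches} at $f$ if $\iota(a)(f)>0$.
\end{defi}

We have $\iota(a,\Omega)\circ\sigma_\lambda=\iota(a+\lambda,\Omega+\lambda)$. By Lemma \ref{lem:regions}(ii), $\iota(a,\Omega)=I(f(c')\mid\B_\Omega)$. Hence $h(a,\Omega)$ decreases as $\Omega$ grows, and by the martingale theorem it tends to $h(a)$ as $\Omega$ exhausts $a$. If $a\neq b$ are sides of $\Omega$, then $(\Omega^a)^b=(\Omega^b)^a$, so the chain rule gives
\begin{equation}\label{eq:square}
h(a,\Omega)-h(a,\Omega^b)=h(b,\Omega)-h(b,\Omega^a).
\end{equation}
By the ergodic theorem for $\sigma_{\alpha^\vee}$, the limit
\begin{equation}\label{eq:halpha}
h_\alpha:=\lim_{k\to\infty}\frac1k\sum_{j=1}^k\iota(a_{\alpha,j})
\end{equation}
exists almost surely and in $L^1$. It is $\cw$-invariant and therefore constant, equal to the mean of the periodic sequence $h(a_{\alpha,j})$. We define $\Phi_\mu=\{\alpha\mid h_\alpha>0\}$. Propositions \ref{prop:balance} and \ref{prop:sym} will show that this agrees with the introduction.

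\subsection{The Summability Estimate}

Fix $v\in\cw\setminus\{0\}$. A root $\beta$, or a half-apartment of direction $\beta$, is called \emph{forward} if $\beta(v)>0$. For a bounded region $\Omega$ and $N\geq0$ we define the tube $\Omega_N=[\Omega\cup(\Omega-Nv)]$. Its support numbers are
\[
k_\gamma(\Omega_N)=k_\gamma(\Omega)+N\max(-\gamma(v),0).
\]
All inclusions between regions below follow by comparing support numbers.

\begin{thm}\label{thm:sum}
If a forward half-apartment $a$ is a side of two bounded regions $\Omega$ and $\Omega'$, then $h(a,\Omega_N)\equiv h(a,\Omega'_N)$.
\end{thm}

\begin{proof}
Call a root $\gamma$ \emph{negligible} if the non-negative sequence
\[
d_N=h(a,\Omega_N)-h(a,(\Omega^b)_N)
\]
is summable for every bounded region $\Omega$, every forward side $a$, and every side $b\neq a$ of direction $\gamma$. It suffices to show that all roots are negligible, since we can then compare $\Omega$ and $\Omega'$ with $[\Omega\cup\Omega']$ by Lemma \ref{lem:regions}(iii).

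If $\gamma(v)<0$, then $(\Omega^b)_N\subset\Omega_{N+1}$. So $d_N\leq h(a,\Omega_N)-h(a,\Omega_{N+1})$, which telescopes.

If $\gamma(v)\geq0$, then $(\Omega^b)_N=(\Omega_N)^b$, and likewise for $a$. So \eqref{eq:square} gives
\begin{equation}\label{eq:swap}
d_N=h(b,\Omega_N)-h(b,(\Omega^a)_N).
\end{equation}
If $\gamma(v)=0$, then $b+v=b$ and $(\Omega^a)_N\subset\Omega_{N+1}+v$. By invariance of $\mu$ we get $d_N\leq h(b,\Omega_N)-h(b,\Omega_{N+1})$, which again telescopes.

The forward roots span a pointed rational cone, and no two are proportional. We can therefore list them as $\beta_1,\dots,\beta_l$ so that $\beta_i$ spans an extremal ray of the cone generated by $\beta_i,\dots,\beta_l$. Suppose that $\beta_1,\dots,\beta_{i-1}$ are negligible and that $b$ has direction $\beta_i$. Choose $t\in\cw$ with $\beta_i(t)=0$ and $\beta_j(t)\geq1$ for $j>i$, and put $\Omega''=[\Omega^a\cup(\Omega+t)]$. The regions $\Omega+t\subset\Omega''$ have the same support numbers in the directions $\beta_i,\dots,\beta_l$. All other directions are negligible and $b$ is a forward side, so Lemma \ref{lem:regions}(iii) gives $h(b,(\Omega+t)_N)\equiv h(b,\Omega''_N)$. On the other hand $b+t=b$, whence
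\[
h(b,(\Omega+t)_N)=h(b,\Omega_N)\geq h(b,(\Omega^a)_N)\geq h(b,\Omega''_N).
\]
Thus \eqref{eq:swap} is summable, and $\beta_i$ is negligible.
\end{proof}

\begin{cor}\label{cor:product}
Let $a$ be a forward side of a region $\Omega$. If $\Omega$ is bounded, then $h(a,\Omega_N)\to h(a)$. If $\Omega-v\subset\Omega$, then $\iota(a,\Omega)=\iota(a)$ almost surely.
\end{cor}

\begin{proof}
By the theorem, $\lim_Nh(a,\Omega_N)$ is the same for all bounded $\Omega$ with side $a$. It lies between $h(a)$ and $h(a,\Omega)$, so it equals $h(a)$. If $\Omega-v\subset\Omega$, then $\Omega$ contains all tubes over one of its chambers along $\partial a$. Hence $h(a,\Omega)=h(a)$, and Lemma \ref{lem:ratio} applies.
\end{proof}

The translated tubes $\Omega_N+Nv=[\Omega\cup(\Omega+Nv)]$ grow forwards from a fixed base. For a forward side $a$ of $\Omega$ we put
\[
\iota_N(a,\Omega)=\iota(a+Nv,\Omega_N+Nv).
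\]
Its mean is $h(a,\Omega_N)$. Comparing with $[\Omega\cup\Omega']$, Theorem \ref{thm:sum} and Lemma \ref{lem:ratio} give $\iota_N(a,\Omega)\approx\iota_N(a,\Omega')$. We therefore write $\iota_N(a)$ for any of these sequences. From the definitions,
\begin{equation}\label{eq:shift}
\iota_N(a+v)\approx\iota_{N+1}(a),\qquad\iota_N(a)\circ\sigma_\lambda\approx\iota_N(a+\lambda).
\end{equation}
By Corollary \ref{cor:product} and Lemma \ref{lem:ratio},
\begin{equation}\label{eq:inprob}
\iota_N(a)-\iota(a+Nv)\to0\quad\text{in probability}.
\end{equation}
The aim of the next two sections is to prove almost sure convergence in \eqref{eq:inprob} for suitable $a$ and $v$.

Finally, pass from $\Omega$ to $[\Omega\cup(\Omega+v)]$ by Lemma \ref{lem:regions}(iii), crossing sides $b_i$ of regions $\Omega^{(i)}$. There are $\beta(v)$ consecutive $b_i$ of each forward direction $\beta$ and no others. The chain rule gives
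\begin{equation}\label{eq:step}
I\big(f|_{\Omega_{N+1}+(N+1)v}\mid\B_{\Omega_N+Nv}\big)=\sum_i\iota_N(b_i,\Omega^{(i)}).
\end{equation}

\subsection{The Entropy Formula}

\begin{prop}\label{prop:balance}
We have $\sum_{\alpha\in\Phi}h_\alpha\alpha=0$. If $\Gamma$ acts freely and cocompactly, then $h_\mu(\sigma_v)$ equals $\eta(v):=\sum_{\alpha\in\Phi}h_\alpha\max(\alpha(v),0)$.
\end{prop}

\begin{proof}
Put $u_N(f)=\log\tmu([f]_{\Omega_N})$. The sequence $h(a_{\beta,j})$ has period $\beta(v)$. So \eqref{eq:step} and Corollary \ref{cor:product} give $\E(u_N-u_{N+1}\circ\sigma_v)\to\eta(v)$. The same statement for $-v$ reads $\E(u_N-u_{N+1})\to\eta(-v)$. The two integrands differ by an integrable coboundary, which has mean zero. Hence $\eta(v)=\eta(-v)$ for all $v$, which is the first claim.

In the free cocompact case the cylinders over $\Omega$ form a finite partition of $\Gamma\backslash\Fl$. If $\Omega\cap(\Omega-v)$ contains a chamber, the join of $N+1$ consecutive translates of this partition consists of the cylinders over $\Omega_N$, and its entropy is $-\E u_N$. Thus $\sigma_v$ has entropy $\eta(v)$ with respect to the partition. Now let $\Omega$ exhaust $\Sigma$.
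\end{proof}

\section{Reflections in Branching Walls}\label{sec:fold}

\subsection{A Coupling}

Fix $\alpha\in\Phi$, a non-zero $v\in\cw$ with $\alpha(v)=0$, and half-apartments $b^\pm$ of directions $\pm\alpha$ with walls $H^\pm$. Given $f$, choose flats $f^+$ and $f^-$ independently, $f^\pm$ according to the conditional measure of $\tmu$ given $f|_{b^\pm}$. The resulting measure on triples is invariant under $\Gamma$ and $\sigma_v$, and all three marginals equal $\tmu$. We condition and take means on this space as before.

Let $D^\pm$ be the event that $f^\pm$ and $f$ differ on one, equivalently on every, chamber outside $b^\pm$ with a panel in $H^\pm$. Given $f$, the two events are independent with probabilities $1-e^{-\iota(b^\pm)}$. Let $D$ be either $D^+$ or $D^+\cap D^-$. This event is $\sigma_v$-invariant. For a bounded region $B$, let $\xi_B$ consist of $1_D$ and the restrictions of the three flats to $B$.

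\begin{lem}\label{lem:side}
For each forward half-apartment $a$ there is a sequence of numbers $e_N(a)$ with the following property. Let $g\in\{f,f^+,f^-\}$, let $\Omega$ and $B$ be bounded regions such that $a$ is a side of $\Omega$, and put
\[
\hat\iota_N=I\big(g|_{(\Omega^a)_N+Nv}\ \big|\ g|_{\Omega_N+Nv},\ \xi_B\big).
\]
Then $\hat\iota_N\approx\iota_N(a)(f)$ and $\E[1_D\hat\iota_N]\equiv e_N(a)$. Moreover,
\[
e_N(a+v)\equiv e_N(a)\qquad\text{and}\qquad e_N(a)\to\E[1_D\,\iota(a)(f)].
\]
\end{lem}

\begin{proof}
Let $\Ga_N$ be generated by $g|_{\Omega_N+Nv}$. The variable $g|_{(\Omega^a)_N+Nv}$ is $\Ga_{N+1}$-measurable, so the symmetry of mutual information gives
\[
0\leq\E[\iota_N(a,\Omega)(g)-\hat\iota_N]\leq\E I(\xi_B\mid\Ga_N)-\E I(\xi_B\mid\Ga_{N+1}).
\]
This is summable, because $\xi_B$ has boundedly many values given $\Ga_0$. Hence $\hat\iota_N\approx\iota_N(a)(g)$ and $\E\hat\iota_N\equiv h(a,\Omega_N)$.

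If we enlarge $\Omega$ and $B$, the integrals of $\hat\iota_N$ over $D$ and over its complement both decrease, by Lemma \ref{lem:ratio}. By Theorem \ref{thm:sum} their sum changes by a summable amount, hence so does each of them. Up to $\equiv$, the sequence $\E[1_D\hat\iota_N]$ is therefore independent of $\Omega$ and $B$.

As $\partial a$ is not parallel to $H^\pm$, we may take $\Omega\subset b^\pm$. Then $(\Omega^a)_N+Nv$ lies in $b^\pm$, where $f^\pm=f$. This shows that neither conclusion depends on $g$. Translating $a$, $\Omega$ and $B$ by $v$ gives $e_N(a+v)\equiv e_N(a)$. The limit follows from \eqref{eq:inprob}, uniform integrability and the invariance of $D$.
\end{proof}

\subsection{An Inequality in Rank Two Residues}

Let $(b,H,f')$ be $(b^+,H^+,f^+)$. If $D=D^+\cap D^-$, we also allow $(b^-,H^-,f^-)$. Let $F$ be the intersection of $H$ with the wall of a forward half-apartment. Every wall through $F$ other than $H$ bounds a forward half-apartment. We list these as $a_1,\dots,a_{m-1}$, by increasing angle between their direction and that of $b$. Then $s_Ha_i=a_{m-i}$.

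\begin{lem}\label{lem:local}
For $1\leq j<m$ there are numbers $J_N\geq0$ with
\[
J_N\equiv\sum_{i\leq j}\big(e_N(a_i)-e_N(s_Ha_i)\big).
\]
If $\sum_NJ_N<\infty$, then $\sum_{i\leq j}\big(\iota_N(a_i)-\iota_N(s_Ha_i)\big)(f)\to0$ almost surely on $D$.
\end{lem}

\begin{proof}
Choose a simplex of codimension two in $F$. The chambers that contain it and lie outside $b$ form a gallery $c_1,\dots,c_m$, where $a_i$ contains $c_i$ but not $c_{i+1}$. The chambers $c_1$ and $c_m$ have panels in $H$. Put $d_i=f(c_i+Nv)$ and $d_i'=f'(c_i+Nv)$.

Let $\Ga_N$ be generated by $\xi_{c_1}$ and $d_1$. The chambers $d_1$ and $d_1'$ are the projections of $f(c_1)$ and $f'(c_1)$ to their common panel. So $\Ga_N$ is also generated by $\xi_{c_1}$ and $d'_1$. For $\Omega=[c_1\cup c_i]$ we have $\Omega_N+Nv=[c_1\cup(c_i+Nv)]$, because $a_1,\dots,a_{i-1}$ are forward. Consequently
\begin{equation}\label{eq:hats}
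I(d_{i+1}\mid\Ga_N,d_i)\qquad\text{and}\qquad I(d'_{i+1}\mid\Ga_N,d'_i)
\end{equation}
are both of the form $\hat\iota_N$ in Lemma \ref{lem:side}, with $a=a_i$. Given $\Ga_N$, the chamber $d_i$ determines its predecessors, and so does $d_i'$.

On $D$ the chambers
\[
d_1,\dots,d_m,d'_m,\dots,d'_1
\]
form a closed non-stuttering gallery of alternating type in a generalized $m$-gon, that is, an apartment. In it $d'_{j+1}$ is opposite to $d_{m-j}$, and $d_m$ is opposite to $d_1'$. Two opposite chambers determine the apartment. Given $\Ga_N$ and $d_{m-j}$, the chambers $d'_{j+1}$ and $d_m$ therefore determine each other. On $D$ we obtain
\[
I(d'_{j+1}\mid\Ga_N)-I(d'_{j+1}\mid\Ga_N,d_{m-j})
=\sum_{i=1}^jI(d'_{i+1}\mid\Ga_N,d'_i)-\sum_{i=m-j}^{m-1}I(d_{i+1}\mid\Ga_N,d_i).
\]
Let $J_N$ be the integral of this function over $D$. Apply Lemma \ref{lem:ratio} to the left side and Lemma \ref{lem:side} to the terms \eqref{eq:hats} on the right.
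\end{proof}

We now sum over $F$. Every root other than $\pm\alpha$ lies in a unique open half-plane $\Pi$ bounded by $\R\alpha$. Let $\beta_1,\dots,\beta_l$ be the roots in $\Pi$, by increasing angle with $\alpha$, and suppose that $v$ is such that they are forward. For $p$ with $\beta_p(\alpha^\vee)>0$, let $\mathcal A_p$ be the set of half-apartments with direction among $\beta_1,\dots,\beta_p$. Define $\mathcal A_p'$ in the same way with $s_\alpha\beta_1,\dots,s_\alpha\beta_p$. Up to $\equiv$ we can form the finite sum
\[
S^p_N=\sum_{a\in\mathcal A_p/\Z v}e_N(a)-\sum_{a\in\mathcal A'_p/\Z v}e_N(a).
\]
Both reflections $s_{H^\pm}$ exchange $\mathcal A_p$ and $\mathcal A'_p$ and commute with translation by $v$. Sort the members $a$ of $\mathcal A_p$ according to $F=\partial a\cap H^+$. Those belonging to a given $F$ form an initial segment $a_1,\dots,a_j$. Hence
\begin{equation}\label{eq:plus}
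S_N^p\equiv\text{a finite sum of sequences $J_N$ for $b^+$},
\end{equation}
and we may choose the representatives modulo $\Z v$ so that any given one of these $F$ occurs. If $D=D^+\cap D^-$, sorting $\mathcal A'_p$ according to $\partial a\cap H^-$ gives in the same way
\begin{equation}\label{eq:minus}
-S_N^p\equiv\text{a finite sum of sequences $J_N$ for $b^-$}.
\end{equation}

\subsection{Invariance under Reflections}

\begin{prop}\label{prop:sym}
For every $\alpha\in\Phi$ we have $h_\alpha=h_{-\alpha}$.
\end{prop}

\begin{proof}
It suffices to show that $h_\alpha>0$ implies $h_{-\alpha}\geq h_\alpha$. Choose $b^+$ such that $D=D^+$ has positive probability. For a given half-plane $\Pi$ choose $v$ as above. Since $D$ is $\sigma_v$-invariant, \eqref{eq:halpha} gives
\[
\sum_{k=1}^{\beta(v)}\E[1_D\,\iota(a_{\beta,k})]=\Prob(D)\,\beta(v)\,h_\beta
\]
for forward $\beta$. Letting $N\to\infty$ in \eqref{eq:plus}, we get
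\[
\sum_{i\leq p}\beta_i(v)\,(h_{\beta_i}-h_{s_\alpha\beta_i})\geq0\qquad\text{whenever }\beta_p(\alpha^\vee)>0.
\]
The ratio $\beta_i(\alpha^\vee)/\beta_i(v)$ is a fixed positive multiple of the cotangent of the angle between $\beta_i$ and $\alpha$, so it decreases with $i$. Summation by parts yields
\[
\sum_{\beta\in\Phi\cap\Pi}h_\beta\,\beta(\alpha^\vee)=\sum_{\beta_i(\alpha^\vee)>0}\beta_i(\alpha^\vee)\,(h_{\beta_i}-h_{s_\alpha\beta_i})\geq0 .
\]
By Proposition \ref{prop:balance}, the sum of these expressions over all $\Pi$ is $2h_{-\alpha}-2h_\alpha$.
\end{proof}

\begin{thm}\label{thm:reflect}
The following holds for almost every $f$. Let $b$ branch at $f$, let $H=\partial b$, and let $a$ be a half-apartment whose wall is not parallel to $H$. Then $\iota(a)(f)=\iota(s_Ha)(f)$. For every $v\in\cw$ that is parallel to $H$ and makes $a$ forward,
\[
\iota_N(a)(f)-\iota_N(s_Ha)(f)\to0 .
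\]
\end{thm}

\begin{proof}
There are only countably many choices, so we fix $b^+=b$, $a$ and $v$. Let $\alpha$ and $\beta$ be the directions of $b$ and $a$. If $\beta(\alpha^\vee)=0$, then $s_Ha=a$. Otherwise we may assume $\beta(\alpha^\vee)>0$, after exchanging $a$ and $s_Ha$.

We may also assume that $b$ branches with positive probability. Then $h_{-\alpha}=h_\alpha>0$, so by \eqref{eq:halpha} some half-apartment $b^-$ of direction $-\alpha$ branches at almost every $f$. It is therefore enough to fix $b^-$ and prove the convergence on $D=D^+\cap D^-$.

Adding \eqref{eq:plus} and \eqref{eq:minus} shows that all the non-negative sequences $J_N$ occurring there are summable. For $F=\partial a\cap H$ we have $a=a_j$ for some $j$. The segments $a_1,\dots,a_j$ and, if $j>1$, $a_1,\dots,a_{j-1}$ occur in \eqref{eq:plus} for suitable values of $p$. Subtracting the two conclusions of Lemma \ref{lem:local} proves the convergence.

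Put $u=1_{\{\iota(b)>0\}}\big(\iota(a)-\iota(s_Ha)\big)$. By the above and \eqref{eq:inprob}, $u\circ\sigma_{Nv}\to0$ in probability. As $\mu$ is invariant, $u=0$.
\end{proof}

Together with \eqref{eq:halpha} and Proposition \ref{prop:sym} this gives the following.

\begin{cor}\label{cor:subsystem}
For $\alpha\in\Phi_\mu$ and $\beta\in\Phi$ we have $h_{s_\alpha\beta}=h_\beta$. In particular $\Phi_\mu$ is a root subsystem of $\Phi$.
\end{cor}

\section{Integrality and Closed Geodesics}\label{sec:quant}

\begin{thm}\label{thm:integer}
Let $\beta\in\Phi$ be oblique to $\alpha\in\Phi_\mu$, and let $v\in\cw$ satisfy $\alpha(v)=0<\beta(v)$. There is an integer $L\geq1$ such that for every half-apartment $a$ of direction $\beta$, almost surely,
\[
q_a:=e^{\iota(a)}\in\{1,\dots,q\},\qquad q_{a+Lv}=q_a,\qquad\iota_N(a)-\log q_{a+Nv}\to0 .
\]
\end{thm}

\begin{proof}
At almost every $f$ two distinct half-apartments of direction $\alpha$ branch. The product of the reflections in their walls is the translation by $k\alpha^\vee$ for some $k\neq0$. We have
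\[
a+\beta(v)k\alpha^\vee=a+k\beta(\alpha^\vee)v .
\]
Put $L=|k\beta(\alpha^\vee)|$, which is positive by obliqueness. Repeated use of Theorem \ref{thm:reflect}, together with \eqref{eq:shift}, gives
\begin{equation}\label{eq:periodic}
\iota(a+Lv)=\iota(a)\qquad\text{and}\qquad\iota_{N+L}(a)-\iota_N(a)\to0
\end{equation}
at $f$, for all $a$ of direction $\beta$. For each $L$ the set where this holds is invariant. By ergodicity one $L$ works almost everywhere.

Fix a bounded region $\Omega$ with side $a$. Put $\Ga_N=\B_{\Omega_N+Nv}$ and $x_N=e^{-\iota_N(a,\Omega)}$. Thus $x_N$ is the conditional probability, given $\Ga_N$, of the realized value of a $\Ga_{N+1}$-measurable variable with at most $q$ possible values. The number $x_{N-L}$ is already $\Ga_N$-measurable.

For $\varepsilon>0$ let $E_N\in\Ga_{N+1}$ be the event $|x_N/x_{N-L}-1|>\varepsilon$. By \eqref{eq:periodic}, almost surely only finitely many $E_N$ occur. L\'evy's conditional Borel--Cantelli lemma then gives $\sum_N\Prob(E_N\mid\Ga_N)<\infty$ almost surely. Let $k_N\leq q$ be the number of values whose conditional probability lies between $(1-\varepsilon)x_{N-L}$ and $(1+\varepsilon)x_{N-L}$. Then
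\[
(1-\varepsilon)k_Nx_{N-L}\leq1-\Prob(E_N\mid\Ga_N)\leq(1+\varepsilon)k_Nx_{N-L}.
\]
As $\varepsilon$ is arbitrary, almost surely all limit points of $(x_N)$ lie in the finite set $\{1,\frac12,\dots,\frac1q\}$. Since $x_{N+L}/x_N\to1$, the sequence converges along each residue class modulo $L$. The function $\iota(a+Nv)$ is constant along such a class, so \eqref{eq:inprob} identifies the limit as $e^{-\iota(a+Nv)}$.
\end{proof}

For a flat $f$ let $\ell_f$ be the parametrized geodesic $t\mapsto f(tv)$. Two parametrized geodesics are \emph{parallel} if their distance is bounded in $t$.

\begin{thm}\label{thm:axis}
Let $v\in\cw\setminus\{0\}$ be orthogonal to $\Phi_\mu$. Suppose that every root not vanishing on $v$ is oblique to some root in $\Phi_\mu$. Then there is an axis $\ell$ of an element of $\Gamma$ such that, for almost every $f$, the geodesic $\ell_f$ is parallel to a $\Gamma$-translate of $\ell$.
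\end{thm}

\begin{proof}
Every forward root satisfies the hypothesis of Theorem \ref{thm:integer} and lies outside $\Phi_\mu$. So $\iota_N(a)\approx0$ for all forward $a$. By \eqref{eq:step}, for almost every $f$ and all large $N$, the restriction of $f$ to $\Omega_{N+1}+(N+1)v$ is the unique extension of $f|_{\Omega_N+Nv}$ that has conditional probability greater than $\frac12$. The forward ray of $\ell_f$ is thus determined by the restriction of $f$ to some bounded region. The same applies to $-v$. Outside a null set, $\ell_f$ therefore takes only countably many values.

By Poincar\'e recurrence, for almost every $f$ there are $N\geq1$ and $\gamma\in\Gamma$ with $\ell_f(\cdot+N)=\gamma\ell_f$. So $\ell_f$ is an axis. The $\Gamma$-orbit of the parallel class of $\ell_f$ is an invariant function with countably many values, hence almost surely constant.
\end{proof}

\section{Homogeneous Measures}\label{sec:sub}

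In this section we assume that \emph{every root is oblique to some root in $\Phi_\mu$}.

\subsection{The Thickness Pattern}

By Theorem \ref{thm:integer} all $q_a(f)$ are integers, and there is a subgroup $A\subset\cw$ of finite index with $q_{a+x}=q_a$ for all $a$ and all $x\in A$. The \emph{pattern} $(q_a(f))_a$ thus takes finitely many values and is $A$-invariant. It is $\B_S$-measurable for every sector $S$, up to null sets. To see this, approximate it in probability by a function of the restriction of $f$ to a bounded region, and use $A$ to translate that region into $S$.

\begin{lem}\label{lem:pattern}
Almost surely $q_a=q_{\bar a}$ for all $a$, so that we may write $q_{\partial a}$ for this number. The function $K\mapsto q_K$ on walls is invariant under the group $W_f$ generated by the reflections $s_H$ with $q_H>1$.
\end{lem}

\begin{proof}
Call a wall branching if one of its half-apartments branches. Let $H$ be such a wall. By Theorem \ref{thm:reflect}, $q_{s_Ha}=q_a$ unless $\partial a$ is parallel to $H$. In the parallel case choose a branching wall $K$ oblique to $H$. Then $K'=s_HK$ is branching, and $s_H=s_{K'}s_Hs_K$. The walls of $a$, $s_Ka$ and $s_Hs_Ka$ are not parallel to $K$, $H$ and $K'$ respectively. So again $q_{s_Ha}=q_a$. Taking $\partial a=H$ gives $q_a=q_{\bar a}$. For a wall that is not branching, both numbers are $1$.
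\end{proof}

\subsection{Construction of the Subbuilding}

Let $\omega$ be a chamber of the sphere $\bd\Sigma$. Choose sectors $S_1\supset S_2\supset\cdots$ of direction $\omega$ such that every sector of this direction contains one of them. Let $\mu_{f,N}$ be the conditional measure of $\tmu$ given $f|_{S_N}$. By Lemma \ref{lem:regions}, $[f]_{S_N}$ is one of finitely many open and closed pieces of $[f]_{S_{N+1}}$. So $\mu_{f,N}$ is almost surely the normalized restriction of $\mu_{f,N+1}$ to this piece. Put
\[
\mathcal L_\omega(f)=\bigcup_N\operatorname{supp}\mu_{f,N},\qquad Y_\omega(f)=\bigcup_{g\in\mathcal L_\omega(f)}g(\Sigma).
\]
Almost surely $f\in\mathcal L_\omega(f)$. The map $Y_\omega$ is $\Gamma$-equivariant, $\cw$-invariant, and $\B_S$-measurable for every sector $S$ of direction $\omega$. Let $r\colon\Delta\to\Sigma$ be given by the retraction from the chamber $f(\omega)$ at infinity \cite[Section 11.7]{AB08}, so that $r\circ g=\mathrm{id}$ for all $g\in\mathcal L_\omega(f)$.

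\begin{prop}\label{prop:building}
For almost every $f$, the set $Y=Y_\omega(f)$ is a subbuilding. A panel $\pi$ of $Y$ with $r(\pi)$ in the wall $K$ lies in exactly $q_K+1$ chambers of $Y$.
\end{prop}

\begin{proof}
\emph{Panels.} Let $a$ be the half-apartment bounded by $K$ that contains $S_N$ for large $N$. Let $c\subset a$ and $c'$ be the chambers on $r(\pi)$. All $g\in\mathcal L_\omega(f)$ through $\pi$ have the same value $g(c)=d$, namely the projection to $\pi$ of a chamber of $f(S_N)$ for large $N$. Corollary \ref{cor:product} applies to $[S_N\cup c]$, with $-v$ in the interior of the direction $\omega$. Moreover the pattern is constant $\mu_{f,N}$-almost everywhere. So under $\mu_{f,N}(\,\cdot\mid g(c)=d)$ the chamber $g(c')$ is uniformly distributed on $q_K$ values, for all large $N$. This proves the second claim.

\emph{Galleries.} For chambers $c,c'$ of $\Sigma$ let $Q(c,c')$ be the product of the $q_K$ over the walls separating them. If two distinct chambers of $Y$ on a panel have the same image under $r$, then the corresponding wall has $q_K>1$. Consider a non-stuttering gallery in $Y$ starting at $d$, and the non-stuttering gallery of the same type in $\Sigma$ starting at $c=r(d)$. The image of the first under $r$ is obtained from the second by folding along walls with $q_K>1$. Corresponding panels thus differ by elements of $W_f$. By Lemma \ref{lem:pattern}, the number of galleries in $Y$ that start at $d$ and have the type of a given minimal gallery from $c$ to $c'$ is $Q(c,c')$.

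\emph{Residues of rank two.} We use the counting argument behind the Moore bound for generalized polygons. Let $\tau$ be a simplex of codimension two in $Y$, and let $Y_\tau$ be the set of chambers of $Y$ containing it. Fix a reduced word for each element of the associated dihedral group. Only the longest element leaves a choice. Distinct galleries of these types starting at $d\in Y_\tau$ have distinct ends. Those lying in $Y$ therefore reach exactly
\[
\sum_{c'\supset r(\tau)}Q(c,c')
\]
chambers of $Y_\tau$, where $c=r(d)$. This sum does not depend on $c\supset r(\tau)$. Indeed, replace $c$ by its neighbor across a wall $K\supset r(\tau)$. If $q_K=1$ no term changes, and if $q_K>1$ the terms are permuted by $s_K$.

All flats of $\mathcal L_\omega(f)$ through $\tau$ contain the projection $d_0$ to $\tau$ of a chamber of $f(S_N)$, for large $N$. So from $d_0$ all of $Y_\tau$ is reached. By the count, the same is true from every $d\in Y_\tau$ and for either choice of the longest word. It follows that a braid move applied to a gallery in $Y$ gives a gallery in $Y$.

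\emph{Convexity.} The set $Y$ is gallery-connected. Take a gallery of least length in $Y$ between two given chambers. If its type were not reduced, Tits' solution of the word problem \cite[Theorem 2.33]{AB08} would provide braid moves producing a repeated letter, and we could shorten it. So it is minimal in $\Delta$. Every other minimal gallery with the same ends arises from it by braid moves, and thus lies in $Y$.
\end{proof}

\begin{lem}\label{lem:uniform}
Let $a$ be a half-apartment containing a sector of direction $\omega$. Given $\B_a$, the extension of $f|_a$ across $\partial a$ is uniformly distributed among the extensions that lie in $Y_\omega(f)$. The support of the conditional measure given $f|_a$ consists of all flats in $Y_\omega(f)$ that extend $f|_a$.
\end{lem}

\begin{proof}
Both $Y_\omega$ and $q_a$ are $\B_a$-measurable. The extension is uniform on $q_a$ values, and these lie in $Y_\omega(f)$. By Proposition \ref{prop:building} there are no other extensions in $Y_\omega(f)$. For the second claim apply the first to all half-apartments containing $a$.
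\end{proof}

\begin{prop}\label{prop:independent}
Almost surely $Y(f):=Y_\omega(f)$ does not depend on $\omega$.
\end{prop}

\begin{proof}
Let $\omega$ and $\omega'$ be adjacent along $\ker\alpha$. Put $Y=Y_\omega(f)$ and $X=Y\cap Y_{\omega'}(f)$, as sets of chambers. By symmetry it suffices to prove $X=Y$.

Let $\bd X$ be the set of chambers of the spherical building $\bd Y$ that are represented by sectors in $X$. It contains the apartment $f(\bd\Sigma)$. It is convex, because $X$ meets each apartment in a convex set of chambers. Call a panel of $\bd X$ \emph{full} if all chambers of $\bd Y$ on it lie in $\bd X$. Projection is a bijection between the chambers on two opposite panels, and it preserves $\bd X$ if both panels belong to $\bd X$. So a panel of $\bd X$ opposite to a full panel is full.

Let $\pi$ be a panel of $\bd\Sigma$ in $\ker\beta$, where $\beta\neq\pm\alpha$. Choose the sign of $\beta$ so that the half-apartments of direction $\beta$ contain sectors of both directions $\omega$ and $\omega'$. A chamber of $\bd Y$ on $f(\pi)$ lies in an apartment of $\bd Y$ that contains $f(\bd a_{\beta,0})$. The corresponding apartment of $Y$ contains $f(a_{\beta,k})$ for some $k$. By Lemma \ref{lem:uniform}, applied to $\omega$ and $\omega'$, it lies in $X$. Thus $f(\pi)$ is full.

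For the panels in $\ker\alpha$, choose a wall $H$ oblique to $\ker\alpha$ with $q_H>1$. Let $b$ be the half-apartment bounded by $H$ that contains sectors of directions $\omega$ and $\omega'$. Let $g$ be a flat in $Y$ that agrees with $f$ exactly on $b$. As before, $g$ lies in $X$. So does the flat that equals $f$ on $\bar b$ and $g\circ s_H$ on $b$. If $\pi\subset\ker\alpha$ lies in $\bd\bar b$, this flat shows that $f(\pi)$ is opposite to $g(-s_H\pi)$. The latter is opposite to $g(s_H\pi)=f(s_H\pi)$, which is full because $s_H\pi\not\subset\ker\alpha$. Hence $f(\pi)$ and $f(-\pi)$ are full.

Every panel of a spherical building has an opposite in any given apartment. So all panels of $\bd X$ are full, and $\bd X=\bd Y$ by connectedness. Every apartment of $Y$ is now the convex hull of two sectors in $X$ of opposite directions. Thus $X=Y$.
\end{proof}

The map $Y(f)$ and the pattern are $\B_a$-measurable for every half-apartment $a$. Lemma \ref{lem:uniform} and the tower property therefore give the following.

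\begin{cor}\label{cor:uniform}
Let $a$ be a side of a region $\Omega$. Given $f|_\Omega$, $Y(f)$ and the pattern, $f|_{\Omega^a}$ is uniformly distributed among the $q_a$ extensions that lie in $Y(f)$.
\end{cor}

\subsection{Finiteness of the Volume}

So far $\mu$ could still be an average over a continuum of subbuildings. We exclude this by counting cylinders. Fix a set $\Fl_0$ of positive measure consisting of all flats with one given pattern $(q_a)$. By Lemma \ref{lem:regions}(iii) there are regions $\Theta_0\subset\Theta_1\subset\cdots$ with $\Theta_{i+1}=(\Theta_i)^{a_i}$, such that $\Theta_0$ is the fundamental chamber and the hull $[B(0,\rho)]$ of every ball of integer radius $\rho\geq1$ occurs. Put $Q_i=q_{a_0}\cdots q_{a_{i-1}}$.

\begin{prop}\label{prop:count}
There are a constant $C$ and a set $G\subset\Fl_0$ of positive measure, contained in one cylinder over $\Theta_0$, such that $G$ meets at most $CQ_i$ cylinders over $\Theta_i$ for every $i$.
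\end{prop}

\begin{proof}
Choose representatives $a$ for the finitely many $A$-orbits of half-apartments. For each of them choose a chamber $c_a$ with side $a$, and a vector $v_a\in A$ to which Theorem \ref{thm:integer} applies. Let $G_0$ be the set of $f\in\Fl_0$ such that
\begin{equation}\label{eq:good}
\iota\big(a+Nv_a,\ [c_a\cup(c_a+Nv_a)]\big)(f)<\log(q_a+1)
\end{equation}
for all representatives $a$ and all $N\geq N_0$. By that theorem, $\mu(\Gamma\backslash(\Fl_0\setminus G_0))\to0$ as $N_0\to\infty$.

Let $i$ be large, let $a$ represent $a_i$, and let $\rho$ satisfy $[B(0,\rho)]\subset\Theta_i\subset[B(0,\rho+1)]$. Let $X_i$ be the set of $x\in A$ such that, for some $N\geq N_0$,
\[
a+x+Nv_a=a_i\qquad\text{and}\qquad[c_a\cup(c_a+Nv_a)]+x\subset\Theta_i .
\]
The point $z$ of $\partial a_i$ closest to the origin has norm $\rho+O(1)$. Distinct roots make an angle of at least $\pi/6$, so $\Theta_i$ contains the half-ball $a_i\cap B(z,\rho/10)$. Hence $|X_i|\geq\kappa\rho^n$ for large $i$, where $\kappa>0$ does not depend on $N_0$. Also, $X_i$ lies in a ball of radius $O(\rho)$ about the origin. Choose $N_0$ large. The pointwise ergodic theorem for $A\cong\Z^n$ then provides a set of $f\in\Fl_0$ of positive measure such that, for all large $i$,
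\begin{equation}\label{eq:majority}
|\{x\in X_i\mid\sigma_xf\in G_0\}|>\frac q{q+1}\,|X_i| .
\end{equation}
Let $G$ be a subset of positive measure on which $f|_{\Theta_0}$ is constant and \eqref{eq:majority} holds for all $i\geq i_0$.

Each $x\in X_i$ defines a list of extensions of $f|_{\Theta_i}$ across $\partial a_i$: those whose conditional probability, given $f$ on the tube belonging to $x$, exceeds $1/(q_{a_i}+1)$. Here we identify extensions from the tube and from $\Theta_i$ by Lemma \ref{lem:regions}(ii). Each list depends only on $f|_{\Theta_i}$ and has at most $q_{a_i}$ entries. For $f\in G$ and $i\geq i_0$, \eqref{eq:good} and \eqref{eq:majority} show that $f|_{\Theta_{i+1}}$ appears on more than a proportion $q/(q+1)$ of the lists. The number of extensions with this property is less than $q_{a_i}(q+1)/q\leq q_{a_i}+1$, so it is at most $q_{a_i}$. The claim follows by induction on $i$.
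\end{proof}

\begin{thm}\label{thm:homogeneous}
There is a subbuilding $Y$ of finite volume such that $\mu$ is the normalized restriction of $\mu_Y$ to an invariant set of positive measure. If $\Phi_\mu=\Phi$, then $\mu=\mu_Y$.
\end{thm}

\begin{proof}
Restrict $\tmu$ to the intersection of $\Fl_0$ with the cylinder over $\Theta_0$ that contains $G$. Disintegrate this finite measure along $f\mapsto Y(f)$ as $\int p_Y\,d\nu(Y)$. By Corollary \ref{cor:uniform}, for all $Y$ outside a $\nu$-null set the probability measure $p_Y$ is carried by the fiber of $Y$ and gives mass $0$ or $1/Q_i$ to each cylinder over $\Theta_i$.

Let $Y_1,\dots,Y_l$ be distinct subbuildings of this kind. The measures $p_{Y_j}$ are mutually singular. For $j\neq k$ the sum of $\min(p_{Y_j},p_{Y_k})$ over the cylinders over $\Theta_i$ therefore tends to zero. In other words, only $o(Q_i)$ cylinders have positive mass for both. Proposition \ref{prop:count} gives
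\[
CQ_i\geq\sum_{j=1}^lQ_i\,p_{Y_j}(G)-o(Q_i),\qquad\text{hence}\qquad\sum_{j=1}^lp_{Y_j}(G)\leq C .
\]
So only countably many such $Y$ have $p_Y(G)>0$. As $\tmu(G)>0$, the measure $\nu$ has an atom $Y$. By ergodicity, $Y(f)\in\Gamma Y$ almost surely.

Let $\tmu'$ be the restriction of $\tmu$ to $\{Y(f)=Y\}$. For a flat $g$ in $Y$ and a chamber $c$ of a bounded region $\Omega$, Corollary \ref{cor:uniform} gives
\[
\tmu'([g]_\Omega)=\tmu'([g]_c)\,\liou_Y([g]_\Omega).
\]
Thus $\theta(g):=\tmu'([g]_c)$ does not depend on $c$, and $\tmu'=\theta\,\liou_Y$. The function $\theta$ is $\cw$-invariant, and it takes the same value on two flats that agree on a chamber.

Fix a positive value $\theta_0$ of $\theta$. Walking along galleries in $Y$ and using Lemma \ref{lem:regions}(ii), we see that every chamber of $Y$ has the form $g(c)$ with $\theta(g)=\theta_0$. By invariance we can take $c$ in a fixed finite set $\mathcal D$ of chambers. For each $c\in\mathcal D$,
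\[
\sum_{d\in\Gamma_Y\backslash Y}\frac{\tmu'\{f\mid f(c)=d\}}{|\operatorname{Stab}_{\Gamma_Y}(d)|}=\mu(\Gamma\backslash\Fl)=1 .
\]
So the volume of $Y$ is at most $|\mathcal D|/\theta_0$, and $\mu$ is absolutely continuous with respect to $\mu_Y$. The density is invariant, hence $\mu$-almost surely constant. This proves the first claim.

Suppose now that $\Phi_\mu=\Phi$. Let $g$ be a flat in $Y$ and $H$ a wall with $q^Y_H(g)>1$. Let $c,c'$ be adjacent across $H$, and let $d''$ be a third chamber of $Y$ on the panel between $d=g(c)$ and $d'=g(c')$. Any two consecutive maps in the list
\[
c\mapsto d,\qquad c'\mapsto d',\qquad c\mapsto d'',\qquad c'\mapsto d
\]
extend to a common flat in $Y$. Hence $\theta(g\circ s_H)=\theta(g)$. For a typical $f$ with $Y(f)=Y$, it follows from Lemma \ref{lem:pattern} that $\theta(f\circ w)=\theta(f)$ for all $w\in W_f\cw$. This set is all of $W_{\rm ext}$, because $W_f$ contains reflections in every direction. So $\theta$ takes one value on all flats whose image contains a given chamber of $f(\Sigma)$. Walking along galleries again, $\theta$ is constant, and $\mu=\mu_Y$.
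\end{proof}

\section{Application to Compact Local Buildings}\label{sec:appl}

Let $\quot=\Gamma\backslash\Delta$ be a compact local building. Formula \eqref{eq:entropy} follows from Propositions \ref{prop:balance} and \ref{prop:sym}. Theorem \ref{thm:A} is then a special case of Theorem \ref{thm:homogeneous}. Note that its hypothesis holds when $\Phi_\mu=\Phi$, because $\Phi$ is irreducible of rank at least two.

\subsection{Buildings of Type \texorpdfstring{$\widetilde A_n$}{An}}

The following proof applies to every $\Gamma$ as in Section \ref{sec:setting}, if positive entropy is read as $\Phi_\mu\neq\emptyset$ and closed as of finite volume.

\begin{proof}[Proof of Theorem \ref{thm:B}]
If $\Phi_\mu=\Phi$, we are in case (i). Otherwise write $\Phi=\{e_i-e_j\mid0\leq i\neq j\leq n\}$. By Corollary \ref{cor:subsystem} there is a partition of $\{0,\dots,n\}$ such that $e_i-e_j\in\Phi_\mu$ exactly when $i$ and $j$ lie in the same block. Some block $I$ has $2\leq|I|\leq n$. Let $v$ be the singular coweight defined by $\sum_{i\in I}e_i$. It is orthogonal to $\Phi_\mu$. A root that does not vanish on $v$ is $\pm(e_i-e_j)$ with $i\in I$ and $j\notin I$, and this root is oblique to $e_i-e_{i'}\in\Phi_\mu$ for $i'\in I\setminus\{i\}$. Theorem \ref{thm:axis} gives an axis $\ell$ of some $\gamma\in\Gamma$, and (ii) follows.

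Now let $n=2$ and $\Phi_\mu=\{\pm\alpha\}$. The parallel set of $\ell$ is a product $\R\times T$ with a tree $T$. Let $\Lambda\subset\Gamma$ be the stabilizer of the parallel class of $\ell$, and let $\Fl_\ell$ be the set of flats with $\ell_f$ parallel to $\ell$. Then $\mu$ is a measure on $\Lambda\backslash\Fl_\ell$. Each $f\in\Fl_\ell$ projects to a geodesic of $T$ with ends $\zeta_\pm(f)$.

The distributions of $\zeta_\pm$ have no atoms. Indeed, $f$ is determined by $\zeta_+(f)$ and its restriction to $a_{\alpha,0}$. Given that restriction, the conditional probability of $\{f\}$ is $\exp(-\sum_{k\geq0}\iota(a_{\alpha,k}))=0$. The same holds for $\zeta_-$.

By recurrence under $\sigma_{\alpha^\vee}$, the end $\zeta_+(f)$ almost surely lies in the limit set of $\Lambda$. So this limit set is infinite. Suppose that $\Lambda$ fixes an end of $T$. Then almost every geodesic has a unique point closest to that end. The $\alpha$-coordinate of this point is a function $t$ on $\Lambda\backslash\Fl_\ell$ with $t\circ\sigma_{\alpha^\vee}=t-2$, which contradicts recurrence. A group acting on a tree with no invariant point, end or line contains a free group $F_2$ \cite{CM87}. So $F_2\subset\Lambda$.

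For $\delta\in\Lambda$ the elements $\gamma^{-k}\delta\gamma^k$ move $\ell(0)$ by a bounded amount, because $\delta\ell$ is parallel to $\ell$. Two of them coincide, so $\delta$ commutes with a positive power of $\gamma$. Hence some $\gamma^k$ with $k\geq1$ centralizes $F_2$, and $F_2\times\Z\subset\Gamma$.
\end{proof}

\subsection{The Entropy Gap}

\begin{proof}[Proof of Corollary \ref{cor:C}]
By strong regularity the numbers $q_K^\Delta$ do not depend on the flat and are invariant under $W_{\rm ext}$. Let $h_\alpha^\Delta$ be the mean of $\log q_K^\Delta$ over the walls parallel to $\ker\alpha$. Then $h_\alpha\leq h^\Delta_\alpha$ and $\log M_\lambda=\sum_{\alpha\in\Phi^+}h_\alpha^\Delta\,\alpha(\lambda)$. By \eqref{eq:entropy} it suffices to find one root with $h_\alpha\leq h_\alpha^\Delta-\frac1{2q}$.

If $\Phi_\mu\neq\Phi$, any root outside $\Phi_\mu$ will do. Otherwise $\mu=\mu_Y$ with $Y\neq\Delta$. By Proposition \ref{prop:building}, a typical pattern has $q_K<q_K^\Delta$ for some wall $K$. No two consecutive walls parallel to $K$ satisfy $q_H=q_H^\Delta$, since reflecting in them would spread this equality to all parallel walls by Lemma \ref{lem:pattern}. In this direction we therefore lose at least $\frac12\log\frac q{q-1}\geq\frac1{2q}$.

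In type $\widetilde A_2$ we have $\log M_\lambda=2\alpha_0(\lambda)\log q$, where $\alpha_0$ is the highest root. If $\Phi_\mu\neq\Phi$, at most one term of \eqref{eq:entropy} is non-zero, and the bound follows. If $\Phi_\mu=\Phi$, we show $h_\alpha\leq\frac12\log q$ for all $\alpha$. This is clear unless two consecutive parallel walls $H,H'$ have $q_H,q_{H'}>1$. In that case, for each oblique wall $K$ with $q_K>1$, the walls $s_HK$ and $s_{H'}K$ form another such pair. So there is such a pair in every direction, and $W_f$ is the whole affine Weyl group. This group is transitive on walls, so $q_K$ is a constant $q_0<q$. The vertex links of $Y$ are then proper subplanes of order $q_0$ in projective planes of order $q$. Bruck's theorem \cite[Theorem 3.7]{HP73} says that this forces $q_0^2\leq q$.

Finally let $X\subsetneq\mathcal S(\quot)$ be non-empty, closed and invariant. As $\lambda$ is strongly dominant, $\sigma_\lambda$ is a one-sided subshift. Its measures of maximal entropy on $X$ thus form a non-empty compact convex set. The other shifts are finite-to-one, so they preserve entropy and act on this set. By the Markov--Kakutani theorem they have a common fixed point. Some ergodic component of it is carried by $X$ and has maximal entropy. This component is not $\mu_\Delta$, which has full support, so the bounds above apply to it.
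\end{proof}

\end{document}
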